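\documentclass[a4paper,10pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\title{Extremal surfaces in empty anti-de Sitter space\\ and the failure of holographic entropy inequalities in the vacuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
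\maketitle

\begin{abstract}
We study spacelike extremal surfaces of codimension two in empty anti-de Sitter space of dimension at least four. We first show that certain small spacetime deformations of a round boundary sphere bound exactly one such surface. We then compute a conditional mutual information of these surfaces as a weighted integral of the squared null shear.

As an application, we find five disjoint regions of a spacelike boundary slice whose Hubeny--Rangamani--Takayanagi entropies violate the conditional Ingleton inequality, by an arbitrarily large factor. This inequality holds for all Ryu--Takayanagi entropies. Since the spacetime is exactly anti-de Sitter, no energy condition or field equation that admits the vacuum can make all the static entropy inequalities covariant.
\end{abstract}

\tableofcontents

\section*{Introduction}

The Ryu--Takayanagi (RT) formula \cite{RT} assigns to a region in the boundary of a time-symmetric slice the least area of a bulk hypersurface homologous to it. Its covariant extension, due to Hubeny, Rangamani and Takayanagi (HRT) \cite{HRT}, uses spacelike extremal surfaces of codimension two, and applies to regions in an arbitrary boundary Cauchy slice. This paper compares the linear inequalities obeyed by the two quantities in the simplest spacetime, empty anti-de Sitter space.

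\subsection*{Motivations}

RT entropies are strongly subadditive \cite{HT} and obey monogamy of mutual information \cite{HHM}. Bao, Nezami, Ooguri, Stoica, Sully and Walter \cite{Bao} identified them with the min-cut functions of weighted graphs. They found infinitely many further inequalities, starting at five regions. Whether these also hold for HRT entropies has been a standing question since then.

The evidence has pointed to a positive answer. Wall \cite{Wall} derived strong subadditivity and monogamy from the null energy condition. Czech and Dong \cite{CD} obtained all the inequalities that are proved by contraction maps, in three bulk dimensions; see also \cite{GGHH1}. Bao and Mezei \cite{BM} treated large regions at late times. Grado-White, Grimaldi, Headrick and Hubeny \cite{GGHH2} reduced the general statement to a geometric conjecture which would provide a graph model. Grimaldi, Headrick and Hubeny \cite{GHH} tested the inequalities on regions lying in one light cone, in perturbations of the vacuum, and the resulting combinatorial condition was studied further in \cite{GHHS}. The inequalities have also been combined with Lorentz symmetry to constrain renormalization group flows \cite{BF}.

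The vacuum is the basic test case. It satisfies the Einstein equations without matter and every usual energy condition, and it describes a state in every holographic conformal field theory. Although the bulk is static, the question is nontrivial there, because the boundary slice need not be a slice of time symmetry.

\subsection*{Outline of the content of the paper}

\subsubsection*{The main result}

Given disjoint regions $A_0,\dots,A_4$ and $X\subset\{1,2,3,4\}$, put $A_X:=A_0\cup\bigcup_{i\in X}A_i$ and let $S(X)$ be the entropy of $A_X$. Thus $A_0$ is included in every union. For distinct $i,j\notin X$ set
\[
I(i:j\,|\,X):=S(Xi)+S(Xj)-S(X)-S(Xij).
\]
The \emph{conditional Ingleton inequality} (cf.\ \cite{Ing}) is
\begin{equation}\tag{Ing}\label{Ing}
I(1:2\,|\,\emptyset)\le I(1:2\,|\,3)+I(1:2\,|\,4)+I(3:4\,|\,\emptyset).
\end{equation}
It holds for all RT entropies; we give a contraction proof in the Appendix.

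\begin{maintheorem}
Let $m\ge2$ and $N\ge1$, and let $M$ be anti-de Sitter space of dimension $m+2$. There are a smooth spacelike Cauchy hypersurface of the conformal boundary and pairwise disjoint subsets $A_0,\dots,A_4$ of it with the following properties.
\begin{enumerate}
\item Every $A_X$ is a closed ball with smooth boundary. Exactly one extremal surface is anchored at $\partial A_X$, and it is homologous to $A_X$.
\item The quantities $I(i:j\,|\,X)$, computed from the areas of these surfaces, have finite limits as the cutoff is removed. The limits do not depend on the boundary defining function.
\item The limits satisfy
\[
I(1:2\,|\,\emptyset)>N\big(|I(1:2\,|\,3)|+|I(1:2\,|\,4)|+|I(3:4\,|\,\emptyset)|\big).
\]
\end{enumerate}
\end{maintheorem}

\subsubsection*{The mechanism}

As in \cite{GHH}, we begin with null deformations of a round region. On a single null plane the vacuum saturates strong subadditivity; this is the Markov property of Casini, Test\'e and Torroba \cite{CTT}. Here we use both null directions. Regions $1$ and $2$ displace the edge of $A_0$ along one of them, and regions $3$ and $4$ along the other. The Markov property then gives $I(3:4\,|\,\emptyset)=0$.

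When regions $1$ and $2$ are thin, $I(1:2\,|\,X)$ measures the squared shear of the extremal surface of $A_X$ (Proposition \ref{P:null} and Lemma \ref{L:shear}). We give $A_0$ a dent, which creates shear. We then choose regions $3$ and $4$ finely interlaced, so that each of them alone fills the dent on average. Adding either one removes almost all of the shear seen by regions $1$ and $2$. A final small tilt makes the slice spacelike.

Section \ref{S:graphs} constructs the extremal surfaces and proves that they have no competitors. Section \ref{S:cmi} removes the cutoff and derives the shear formula. Section \ref{S:app} contains the proof of the Main Theorem.

\section{Preliminaries}

\subsection{Anti-de Sitter space and HRT entropy}

Let $M$ be the simply connected anti-de Sitter space of dimension $m+2\ge4$ and curvature $-1$. Let $\overline M$ be its conformal completion, with boundary $\R\times\mathbb S^m$. Write
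\[
\HH:=\{x=(y,z):y\in\R^{m-1},\ z>0\},\qquad \dd\mu:=z^{-m}\dd x,\qquad \rho:=\frac{z}{1+|x|^2}.
\]
The Poincar\'e patch of $M$ is $\HH\times\R^2$, with coordinates $(x,a,b)$ and metric
\[
g=z^{-2}\langle\cdot,\cdot\rangle,\qquad \langle\cdot,\cdot\rangle=|\dd x|^2+2\,\dd a\,\dd b .
\]
We call the points of $\{z=0\}$ \emph{finite} boundary points. If $|x|\to\infty$ with $(a,b)$ bounded, then $(x,a,b)$ tends to spatial infinity $i^0\in\partial M$. The symbols $\nabla$, $\Delta$, $\dv$ refer to the Euclidean metric unless they carry a subscript.

The slice $\{a=b=0\}$ is hyperbolic space, and $\mu$ is its volume measure. We have $\rho=1/(2\cosh R)$, where $R$ is the hyperbolic distance from $(0,1)$. Throughout the paper
\begin{equation}\label{E:s}
s:=m-\tfrac12,\qquad\text{so that}\quad \rho^s\in L^1(\mu).
\end{equation}

\begin{definition}
A \emph{surface anchored at} $\Gamma\subset\partial M$ is a smooth embedded spacelike $m$-dimensional submanifold $\Sigma\subset M$ without boundary, possibly disconnected, whose closure in $\overline M$ is compact and equal to $\Sigma\cup\Gamma$. It is \emph{extremal} if its mean curvature vector vanishes.
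\end{definition}

The HRT surface $\Sigma_A$ of a region $A$ is the one of least area among the extremal surfaces anchored at $\partial A$ and homologous to $A$. For our regions there will be only one candidate. We fix a smooth defining function $r$ of $\partial M$ and use units in which the regularized entropy is
\[
S_\varepsilon(A):=\mathrm{Area}\big(\Sigma_A\cap\{r\ge\varepsilon\}\big).
\]
On $\{|a|,|b|\le\frac12\}$ every defining function has the form
\begin{equation}\label{E:r}
r=\rho\,e^{\varphi},\qquad |\varphi|\le C,\qquad |\nabla\varphi|\le C(1+|x|)^{-2}.
\end{equation}
This is immediate for the standard choice $2z\,[(1+|x|^2+2ab)^2+2(a-b)^2]^{-1/2}$. Any other choice differs from it by a smooth positive factor on $\overline M$, and the inversion $P\mapsto P/\langle P,P\rangle$ provides smooth coordinates near $i^0$.

\subsection{The equation for extremal graphs}

Let $\mathbf H$ be the mean curvature vector of a spacelike surface with respect to the flat metric $\langle\cdot,\cdot\rangle$. By the conformal transformation law, the surface is extremal for $g$ if and only if
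\begin{equation}\label{E:conf}
\mathbf H+\frac mz\,\partial_z^{\perp}=0 .
\end{equation}
Consider the graph of a map $u=(a,b):\HH\to\R^2$ with small gradient. The flat metric induces on it $\gamma=\mathrm{Id}+\nabla a\otimes\nabla b+\nabla b\otimes\nabla a$. The left side of \eqref{E:conf} is the normal part of the vector $(0,\cM(u))$, where
\[
\cM(u):=\gamma^{kl}\partial_{kl}u-\frac mz\,\partial_zu .
\]
The area element of the graph for $g$ is $F(\nabla u)\,\dd\mu$, with
\begin{equation}\label{E:F}
F(p,q):=\sqrt{(1+p\cdot q)^2-|p|^2|q|^2}=1+p\cdot q-\tfrac12|p|^2|q|^2+O(|p|^3).
\end{equation}
Thus an extremal graph satisfies both $\cM(u)=0$ and $\dv(z^{-m}DF(\nabla u))=0$.

The linearization of $\cM$ at zero is
\[
L:=\Delta-\frac mz\,\partial_z=z^m\dv(z^{-m}\nabla\,\cdot\,).
\]
If $a\equiv0$, then $F\equiv1$ and $\cM(u)=Lu$ exactly. In terms of the hyperbolic Laplacian,
\begin{equation}\label{E:hyp}
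z^2L(zh)=z(\Delta_\HH-m)h .
\end{equation}

All our integrations by parts will rest on the following observation.

\begin{lemma}\label{L:div}
Let $Z$ be a $C^1$ vector field on $\HH$. If $|Z|/z$ and $z^m\dv(z^{-m}Z)$ belong to $L^1(\mu)$, then $\int_\HH\dv(z^{-m}Z)\,\dd x=0$.
\end{lemma}

\begin{proof}
Test against compactly supported functions $0\le\chi\le1$ which equal $1$ on larger and larger hyperbolic balls and satisfy $z|\nabla\chi|\le2$.
\end{proof}

\subsection{Weighted H\"older spaces}

We use scale invariant norms, as in Graham--Lee \cite{GL}. For $x=(y,z)$ let $|v|_{k,x}$ be the $C^{k,1/2}$ norm of $x'\mapsto v(x+zx')$ on $\{|x'|\le\frac12\}$. For a positive function $\omega$, let $C^k_\omega$ be the Banach space with norm $\sup_x|v|_{k,x}/\omega(x)$.

\begin{definition}
A smooth function $\omega>0$ on $\HH$ is an \emph{admissible weight} if $z^2L\omega\le-\omega$ and $z|\nabla\omega|\le(m+1)\,\omega$.
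\end{definition}

Sums of admissible weights are admissible. Let $P_{y'}(x):=z/(z^2+|y-y'|^2)$. Then $\Delta_\HH P_{y'}^s=\frac s2P_{y'}^s$ and $\Delta_\HH\rho^s\le\frac s2\rho^s$. Since $m-\frac s2\ge1$, formula \eqref{E:hyp} shows that
\[
z,\qquad z\rho^s,\qquad \omega_U:=z\int_UP_{y'}^s\,\dd y'
\]
are admissible, for any nonempty bounded open set $U\subset\R^{m-1}$. Moreover $\omega_U\le Cz^{1/2}$ everywhere, and $\omega_U\le C|x|^{1-s}$ for large $|x|$. Hence $\omega_U$ is bounded and tends to zero as $|x|\to\infty$.

\begin{lemma}\label{L:iso}
There is $\varepsilon_0=\varepsilon_0(m)>0$ with the following property. Let
\[
\cL v=z^2Lv+E^{kl}z^2\partial_{kl}v+E^kz\,\partial_kv
\]
act on $\R^2$-valued functions, where the matrix coefficients satisfy $\sup_x|E|_{0,x}\le\varepsilon_0$. Then $\cL:C^2_\omega\to C^0_\omega$ is an isomorphism for every admissible $\omega$, with $\|\cL^{-1}\|\le C(m)$. The inverses for two admissible weights agree on their common domain.
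\end{lemma}

\begin{proof}
Suppose first that $E=0$, and let $h\in C^0_\omega$ have norm one. Solve $z^2Lv=h$ with zero Dirichlet data on an exhaustion of $\HH$ by balls. The maximum principle gives $|v|\le\omega$ componentwise. Interior Schauder estimates \cite[Chapter 6]{GT} then give a limit solution with norm at most $C(m)$ in $C^2_\omega$.

If $v\in C^2_\omega$ and $Lv=0$, then each component $\psi$ of $v/\omega$ is bounded and solves $\Delta_\HH\psi+B\psi=c\,\psi$. Here $B$ is a vector field of bounded hyperbolic length, and $c\ge1$. The Omori--Yau maximum principle \cite{Yau}, applied to $\pm\psi$, gives $\psi=0$.

The general case follows by a Neumann series. The last assertion follows from uniqueness for the sum of the two weights.
\end{proof}

For $f\in C_c^\infty(\R^{m-1})$ define
\[
\alpha_f(y,z):=\big(K(\cdot,z)*f\big)(y),\qquad K(y,z):=\frac{c_m\,z^{m+1}}{(z^2+|y|^2)^m},
\]
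where $c_m$ is chosen so that $\int K\,\dd y=1$. By \eqref{E:hyp} we have $L\alpha_f=0$. Since $K(\cdot,1)$ has a finite first moment, $|\alpha_f(y,z)-f(y)|\le Cz$.

\section{Extremal surfaces with prescribed boundary}\label{S:graphs}

Fix nonempty bounded open sets $U_1,\dots,U_4\subset\R^{m-1}$ with pairwise disjoint closures, and functions $f_i\in C_c^\infty(U_i)$. Constants may depend on these data. For $c=(c_1,\dots,c_4)\in(\R^2)^4$ let
\[
\Gamma_c:=\Big\{\Big(y,\,0,\,\sum_ic_if_i(y)\Big):y\in\R^{m-1}\Big\}\cup\{i^0\}\subset\partial M .
\]
Put $\lambda_i:=\min\{1,\omega_{U_i}/z\}$. On a set where $\dist(y,U_i)$ is bounded away from zero, we have $\lambda_i\le C\rho^s$. Consequently
\begin{equation}\label{E:prod}
\lambda_i\lambda_j\le C\rho^s\quad\text{on }\HH,\qquad i\ne j .
\end{equation}
Finally let $\tilde f_i(y,z):=f_i(y)\zeta(z)$, where $\zeta$ is smooth, equals $1$ near $0$, and vanishes for $z\ge1$.

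\subsection{Existence and decay}

\begin{proposition}\label{P:exist}
There are a ball $\cB$ about $0$ in $(\R^2)^4$ and a smooth map $\cB\ni c\mapsto v_c\in C^2_z$, with $v_0=0$, such that $u_c:=\sum_ic_i\tilde f_i+v_c$ has the following properties.
\begin{enumerate}
\item $\cM(u_c)=0$ and $|u_c(x)|+|\nabla u_c|_{1,x}\le C|c|$. Moreover $u_c(x)\to0$ as $|x|\to\infty$. In particular, the graph $\Sigma_c$ of $u_c$ is an extremal surface anchored at $\Gamma_c$.
\item Let $w_i$ be the derivative of $u_c$ with respect to $c_i$ in a direction $e_i\in\R^2$, with $|e_i|\le1$. For $i\ne j$, let $w_{ij}$ be the corresponding mixed second derivative. Then, uniformly in $c$,
\begin{equation}\label{E:decay}
z^{-1}|w_i-e_i\tilde f_i|+|\nabla w_i|_{1,x}\le C\lambda_i,\qquad z^{-1}|w_{ij}|+|\nabla w_{ij}|\le C\rho^s .
\end{equation}
\item If $c_i=(0,b_i)$ for every $i$, then $u_c=(0,\sum_ib_i\alpha_{f_i})$.
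\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step 1.} Existence.
Consider the map
\[
(\R^2)^4\times C^2_z\ni(c,v)\longmapsto z^2\cM\Big(\sum_ic_i\tilde f_i+v\Big)\in C^0_z .
\]
It is smooth near the origin, since $\nabla u$ and $z\nabla^2u$ lie in the Banach algebra $C^0_1$ and $\gamma^{kl}$ is an analytic function of $\nabla u$. Its $v$-derivative at the origin is $z^2L$. Lemma \ref{L:iso} and the implicit function theorem give $v_c$, together with the bound on $\nabla u_c$. The solution is smooth in $\HH$ by elliptic regularity. The local uniqueness in the implicit function theorem gives assertion 3.

\textbf{Step 2.} First derivatives.
After shrinking $\cB$, the linearization $\cL_c$ of $z^2\cM$ at $u_c$ satisfies the hypothesis of Lemma \ref{L:iso}. We have
\[
\cL_c(w_i-e_i\tilde f_i)=-\cL_c(e_i\tilde f_i).
\]
The local norm $|\cdot|_{0,x}$ of the right side is $O(z)$, and it vanishes unless $z\le2$ and $\dist(y,\supp f_i)\le z/2$. On that set $\omega_{U_i}\ge C^{-1}z^{1/2}$. So the right side is bounded in both $C^0_z$ and $C^0_{\omega_{U_i}}$, and Lemma \ref{L:iso} gives the first estimate in \eqref{E:decay}. Integrating along the segment from $0$ to $c$, we obtain $|u_c|\le C|c|\sum_i(|\tilde f_i|+\omega_{U_i})$. This completes assertion 1.

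\textbf{Step 3.} Mixed derivatives.
We know that $w_{ij}\in C^2_z$. Differentiating the equation twice gives
\[
\cL_cw_{ij}=-z^2\big[D\gamma^{kl}(\nabla w_i)\,\partial_{kl}w_j+D\gamma^{kl}(\nabla w_j)\,\partial_{kl}w_i+D^2\gamma^{kl}(\nabla w_i,\nabla w_j)\,\partial_{kl}u_c\big].
\]
By Step 2 and \eqref{E:prod}, the right side is bounded in $C^0_{z\rho^s}$. Lemma \ref{L:iso} gives the second estimate in \eqref{E:decay}.
\end{proof}

\subsection{Uniqueness among all extremal surfaces}

The HRT prescription minimizes over all extremal surfaces, so we must exclude competitors which are not small graphs. The proof slides a barrier until the first causal contact. Comparisons along null directions of this kind go back to Wall \cite{Wall} and Engelhardt--Wall \cite{EW}.

\begin{theorem}\label{T:unique}
After shrinking $\cB$, the following holds. Let $c\in\cB$, and suppose that the product of the two components of each $c_i$ is nonnegative. Then $\Sigma_c$ is the only extremal surface in $M$ anchored at $\Gamma_c$.
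\end{theorem}

\begin{proof}
Let $\Sigma$ be such a surface, and write $u=u_c$. Note that $ab\ge0$ on $\Gamma_c$.

\textbf{Step 1.} Bounds from linear functions.
Call a function \emph{linear} if it is a linear combination of
\[
\ell_\infty=\frac1z,\qquad\frac{y_k}z,\qquad\frac az,\qquad\frac bz,\qquad\ell_*=\frac{|x|^2+2ab}{z}.
\]
These are the coordinates of the quadric model. They extend to all of $M$ and satisfy
\begin{equation}\label{E:quadric}
\ell_\infty\ell_*-\sum_k(y_k/z)^2-2(a/z)(b/z)=1 .
\end{equation}
A linear function has $\nabla_g^2\ell=\ell g$, so $\Delta_\Sigma\ell=m\ell$ for the metric induced by $g$. The product $r\ell$ is continuous on $\overline M$. Its sign at a finite boundary point is that of $z\ell$, and its sign at $i^0$ is that of the coefficient of $\ell_*$.

Let $\Sigma'$ be a component of $\Sigma$, and let $\Gamma'\subset\Gamma_c$ be its set of limit points in $\partial M$. We claim that
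\begin{equation}\label{E:hull}
r\ell\ge0\text{ on }\Gamma'\quad\Longrightarrow\quad\ell>0\text{ on }\Sigma'\ \text{ or }\ \ell\equiv0\text{ on }\Sigma' .
\end{equation}
Indeed, $r(\ell_\infty+\ell_*)>0$ on $\Gamma_c$. Hence, for $t>0$, the function $\ell+t(\ell_\infty+\ell_*)$ tends to $+\infty$ at $\Gamma'$. By the equation it cannot have a negative minimum. Letting $t\downarrow0$ and using the strong maximum principle proves \eqref{E:hull}.

If $\Gamma'\subset\{i^0\}$, then \eqref{E:hull} forces $\ell_\infty$, $y_k/z$, $a/z$, $b/z$ to vanish on $\Sigma'$, contrary to \eqref{E:quadric}. So $\Gamma'$ contains a finite point. Then \eqref{E:hull} gives $\ell_\infty>0$ on $\Sigma'$, and by connectedness $\Sigma'$ lies in the Poincar\'e patch.

Let $D>0$ bound both components of $u$. Applying \eqref{E:hull} to $(D\pm a)/z$ and $(D\pm b)/z$, we get $|a|,|b|\le D$ on $\Sigma$. Next, let $y_0$ be at distance $d>0$ from $\bigcup_iU_i$. Apply \eqref{E:hull} to
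\[
z^{-1}\big[Dd^{-2}(|y-y_0|^2+z^2+2ab)\pm a\big],
\]
and to the same expression with $\pm b$ in place of $\pm a$. At the points of $\Sigma$ with $y=y_0$ we obtain
\begin{equation}\label{E:far}
|a|,|b|\le Dd^{-2}(z^2+2D^2).
\end{equation}

\textbf{Step 2.} The barriers.
Let $e=(1,1)\in\R^2$. Fix a small $\kappa>0$, and for $T\ge0$ set $u^T:=u+(T+\kappa z)e$. If $\cB$ and $\kappa$ are small, both components of $u^T$ have gradient at most $\frac12$. Since $z|\nabla^2u|\le C|c|$, we also have
\begin{equation}\label{E:barrier}
\cM(u^T)=-\frac\kappa z\,(me+E),\qquad|E|\le C|c|\le\tfrac12 .
\end{equation}
For $P\in\Sigma$ and $x\in\HH$ put
\[
Q_T(x):=(x,u^T(x)),\qquad\sigma_T(P,x):=\langle P-Q_T(x),P-Q_T(x)\rangle .
\]
We claim that $\sigma_T>0$ for all $T>0$. This is clear for $T>2D$, because the last two components of $P-Q_T(x)$ are then negative. Suppose that the claim fails. Let $T_0>0$ be the supremum of those $T$ for which $\sigma_T\le0$ somewhere. Then $\sigma_T>0$ for $T>T_0$, and $\sigma_{T_0}\ge0$.

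\textbf{Step 3.} There is an interior contact.
Choose $T_n\to T_0$ and $(P_n,x_n)$ with $\sigma_{T_n}(P_n,x_n)\le0$. The last two components of $P_n-Q_{T_n}(x_n)$ have nonpositive product. It follows that $T_n+\kappa z(x_n)\le2D$, and then that $P_n-Q_{T_n}(x_n)$ is bounded. If $|x_n|\to\infty$ along a subsequence, then \eqref{E:far} and the decay of $u$ make both components negative, which is impossible. So a subsequence converges to a pair $(P,x)$ with $\sigma_{T_0}(P,x)=0$. Write $Q=Q_{T_0}(x)$, and let $z_P,z_Q\ge0$ be the $z$-coordinates of $P,Q$.

Suppose that $z_P=0$. Then $P\in\Gamma_c$, so $P=(x',u(x'))$ for some $x'$. The inequality $(p-t)(q-t)\ge-(p-q)^2/4$ for real numbers, together with the gradient bound, gives $\sigma_{T_0}(P,x)\ge|x-x'|^2/2$. If $x=x'$, then $\sigma_{T_0}(P,x)=2T_0^2$. In both cases we have a contradiction.

Suppose that $z_Q=0<z_P$. Then $\sigma_{T_0}(\cdot,x)/z$ is a linear function which is nonnegative on $\Sigma$ and vanishes at $P$. It therefore vanishes on the component of $P$. Hence $\sigma_{T_0}(\cdot,x)$ vanishes at a finite point of $\Gamma_c$, which we have just excluded. Thus $z_P,z_Q>0$.

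\textbf{Step 4.} The case $P=Q$.
Define $h=(h^a,h^b):=(a,b)-u^{T_0}(x)$ on the Poincar\'e patch. Compare a point of $\Sigma$ with the point of the barrier over the same $x$. This gives $2(h^a-t)(h^b-t)>0$ on $\Sigma$ for every $t>0$, and so $h^a,h^b\le0$ on $\Sigma$.

Both components thus have a maximum at $P$, and $\Sigma$ is tangent to the barrier there. By \eqref{E:conf}, the Laplacian of $h|_\Sigma$ at $P$, for the metric induced by $\langle\cdot,\cdot\rangle$, equals
\[
-\gamma^{kl}\partial_{kl}u^{T_0}+\dd h(\mathbf H)=-\cM(u^{T_0}).
\]
Its components are positive by \eqref{E:barrier}, a contradiction.

\textbf{Step 5.} The case $P\ne Q$.
The vector $k=(k_x,k^a,k^b):=P-Q$ is null. Since $\sigma_{T_0}$ has a minimum, $k$ is normal to both surfaces. The two tangent spaces are complements of $\R k$ in $k^\perp$. So they have orthonormal bases $(X_l)$ at $P$ and $(X_l')$ at $Q$ with $X_l'-X_l\in\R k$.

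Move $P$ and $Q$ along geodesics of the metrics induced by $\langle\cdot,\cdot\rangle$, with velocities $z_PX_l$ and $z_QX_l'$. Summing the second derivatives of $\sigma_{T_0}/2$ over $l$, and using \eqref{E:conf} and $\langle k,\partial_z\rangle=z_P-z_Q$, we find
\begin{equation}\label{E:contact}
0\le m(z_P-z_Q)^2+z_P^2\langle k,\mathbf H_P\rangle-z_Q^2\langle k,\mathbf H_Q\rangle=-z_Q^2\big\langle k,(0,\cM(u^{T_0}))\big\rangle .
\end{equation}

Put $n:=|k^a|+|k^b|$, which is positive because $k$ is null and nonzero. Normality to the barrier gives $|k_x|\le n/2$, and nullity gives $-2k^ak^b=|k_x|^2$. Therefore $(k^a+k^b)^2=n^2-2|k_x|^2\ge n^2/2$. Moreover,
\[
0<\sigma_{T_0+t}(P,x)=-2t(k^a+k^b)+2t^2\qquad\text{for all }t>0,
\]
so $k^a+k^b\le-n/2$. Now \eqref{E:barrier} yields
\[
\big\langle k,(0,\cM(u^{T_0}))\big\rangle\ge\frac{\kappa}{z_Q}\cdot\frac{(m-1)\,n}{2}>0,
\]
which contradicts \eqref{E:contact}.

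\textbf{Step 6.} Conclusion.
We have proved that $\sigma_T>0$ for all $T>0$. As in Step 4, this gives $(a,b)\le u(x)+\kappa ze$ componentwise on $\Sigma$. Let $\kappa\downarrow0$. The isometry $(a,b)\mapsto(-a,-b)$ gives the reverse inequalities, so $\Sigma\subset\Sigma_c$. Being nonempty, open and closed in $\Sigma_c$, the surface $\Sigma$ equals $\Sigma_c$.
\end{proof}

\begin{remark}\label{R:homology}
The hypersurface $\{(x,u_c(x)+te):t\le0\}$ is spacelike. It is bounded by $\Sigma_c$ and by a boundary region with edge $\Gamma_c$. Hence $\Sigma_c$ satisfies the homology condition.
\end{remark}

\section{Conditional mutual information}\label{S:cmi}

\subsection{Removing the cutoff}

We may assume that $|u_c|\le\frac12$ for $c\in\cB$. For $i\ne j$ and $w_i,w_j$ as in Proposition \ref{P:exist}, define
\[
J_{ij}(c;e_i,e_j):=\int_\HH D^2F(\nabla u_c)(\nabla w_i,\nabla w_j)\,\dd\mu .
\]
By \eqref{E:decay} and \eqref{E:prod}, the integrand is bounded by $C\rho^s$. Hence $J_{ij}$ is finite, bilinear in $(e_i,e_j)$, and continuous in $c$.

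\begin{proposition}\label{P:limit}
Let $c(t,t')$ be obtained from $c$ by adding $te_i$ to $c_i$ and $t'e_j$ to $c_j$. Assume that $c(t,t')\in\cB$ for $t,t'\in[0,1]$. Write $S_\varepsilon^{tt'}$ for the area of $\Sigma_{c(t,t')}\cap\{r\ge\varepsilon\}$, and $F^{tt'}:=F(\nabla u_{c(t,t')})$. Then
\begin{align*}
\lim_{\varepsilon\downarrow0}\big(S^{10}_\varepsilon+S^{01}_\varepsilon-S^{00}_\varepsilon-S^{11}_\varepsilon\big)
&=\int_\HH\big(F^{10}+F^{01}-F^{00}-F^{11}\big)\,\dd\mu\\
&=-\int_0^1\!\!\int_0^1J_{ij}\big(c(t,t');e_i,e_j\big)\,\dd t\,\dd t' .
\end{align*}
In particular, the limit is independent of $r$ and continuous in $(c,e_i,e_j)$.
\end{proposition}

\begin{proof}
\textbf{Step 1.} The first equality.
Let $\HH_i$ be the set where $\dist(y,U_i)\ge\frac12\dist(U_i,U_j)$. On $\HH_i$, group the four solutions into two pairs $u,u'$ which differ only in $c_i$. By \eqref{E:decay},
\[
|F(\nabla u)-F(\nabla u')|\le C\rho^s,\qquad|u-u'|\le Cz\rho^s\qquad\text{on }\HH_i .
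\]
Let $r_u(x):=r(x,u(x))$. By \eqref{E:r} we have $|\log r_u-\log r_{u'}|\le C\rho^{s+1}$ on $\HH_i$. So the sets $\{r_u\ge\varepsilon\}$ and $\{r_{u'}\ge\varepsilon\}$ differ there only within
\[
\{|\log(r_u/\varepsilon)|\le C\varepsilon^{s+1}\}.
\]
In hyperbolic polar coordinates, \eqref{E:r} gives $\partial_R\log r_u=-1+O(\rho)$. The last set therefore has $\mu$-measure $O(\varepsilon^{s+1-(m-1)})$, which tends to zero.

On $\HH\setminus\HH_i$ we argue in the same way, with $j$ in place of $i$. The first equality now follows from \eqref{E:s} and dominated convergence.

\textbf{Step 2.} The second equality.
We have
\[
\partial_t\partial_{t'}F^{tt'}=D^2F(\nabla w_i,\nabla w_j)+DF\cdot\nabla w_{ij},
\]
and both terms are $O(\rho^s)$. The second term has integral zero. This follows from Lemma \ref{L:div} with $Z=DF(\nabla u)\,w_{ij}$, the Euler--Lagrange equation, and \eqref{E:decay}. Fubini's theorem completes the proof.
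\end{proof}

\subsection{Surfaces in a null plane and their shear}

Write $\alpha_i:=\alpha_{f_i}$. For $f\in C_c^\infty$ with support disjoint from $\overline U_1\cup\overline U_2$, define
\[
\mathcal Q(f):=\int_\HH|\nabla\alpha_f|^2\,\nabla\alpha_1\cdot\nabla\alpha_2\,\dd\mu .
\]
The integral converges absolutely, by the bound \eqref{E:dom} below.

\begin{proposition}\label{P:null}
Let $c=\big(0,0,(0,b_3),(0,b_4)\big)\in\cB$ and $e_1=e_2=(1,0)$. Then
\[
J_{12}(c;e_1,e_2)=-\mathcal Q(b_3f_3+b_4f_4).
\]
\end{proposition}

\begin{proof}
Put $f=b_3f_3+b_4f_4$, so that $u_c=(0,\alpha_f)$. Since the first component of $u_c$ vanishes, the first component of the linearized equation is governed by $L$ alone. By Lemma \ref{L:iso} and \eqref{E:decay}, for $i=1,2$ we have $w_i=(\alpha_i,\beta_i)$, where $|\beta_i|\le Cz\lambda_i$. The expansion \eqref{E:F} gives
\[
D^2F(\nabla w_1,\nabla w_2)=\nabla\alpha_1\cdot\nabla\beta_2+\nabla\alpha_2\cdot\nabla\beta_1-|\nabla\alpha_f|^2\,\nabla\alpha_1\cdot\nabla\alpha_2 .
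\]
The field $Z=\beta_2\nabla\alpha_1+\beta_1\nabla\alpha_2$ satisfies $|Z|/z\le C\lambda_1\lambda_2\le C\rho^s$. By Lemma \ref{L:div}, the sum of the first two terms integrates to zero.
\end{proof}

Let $\mathring\nabla^2$ denote the trace-free Hessian. Up to normalization, $\mathring\nabla^2\alpha_f$ is the shear of the graph of $(0,\alpha_f)$ along the null normal transverse to the plane $\{a=0\}$.

\begin{lemma}\label{L:shear}
Assume that $f_1,f_2$ are nonnegative and nonzero. Let $V$ be an open ball whose closure is disjoint from $\overline U_1\cup\overline U_2$, and let $f\in C_c^\infty(V)$.
\begin{enumerate}
\item We have $\displaystyle\mathcal Q(f)=\int_\HH\alpha_1\alpha_2\,|\mathring\nabla^2\alpha_f|^2\,\dd\mu$. This is positive unless $f=0$.
\item If $f^k\in C_c^\infty(V)$ are uniformly bounded and converge weakly to $f$, then $\mathcal Q(f^k)\to\mathcal Q(f)$.
\end{enumerate}
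\end{lemma}

\begin{proof}
For a bounded set $U$ let $\Lambda_U:=K*\mathbf 1_U\le1$. Since $|\nabla^lK|\le C_lz^{-l}K$, we have
\[
|\nabla^l\alpha_f|\le C_l\|f\|_\infty z^{-l}\Lambda_V ,
\]
and similarly for $\alpha_1,\alpha_2$. Where $y$ stays away from $U$, we have $\Lambda_U\le Cz^{m+1}(1+|x|)^{-2m}$. At each point this applies to at least two of the four factors $\Lambda_{U_1},\Lambda_{U_2},\Lambda_V,\Lambda_V$. Hence
\begin{equation}\label{E:dom}
z^{-m-4}\Lambda_{U_1}\Lambda_{U_2}\Lambda_V^2\le Cz^{m-2}(1+|x|)^{-4m}\in L^1(\HH,\dd x),
\end{equation}
where we used $m\ge2$. In assertion 2 we have $\nabla\alpha_{f^k}\to\nabla\alpha_f$ pointwise, so that assertion follows by dominated convergence.

For assertion 1, use $\Delta\alpha=m\,\partial_z\alpha/z$ to compute
\[
L(\alpha_1\alpha_2)=2\nabla\alpha_1\cdot\nabla\alpha_2,\qquad
L|\nabla\alpha_f|^2=2|\nabla^2\alpha_f|^2-\frac{2m}{z^2}(\partial_z\alpha_f)^2=2|\mathring\nabla^2\alpha_f|^2 .
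\]
The formula follows from Lemma \ref{L:div} with
\[
Z=|\nabla\alpha_f|^2\,\nabla(\alpha_1\alpha_2)-\alpha_1\alpha_2\,\nabla|\nabla\alpha_f|^2,
\]
whose hypotheses hold by \eqref{E:dom}.

Finally, $\alpha_1\alpha_2>0$ on $\HH$. So if $\mathcal Q(f)=0$, then $\nabla^2\alpha_f$ is everywhere a multiple of the identity. As $m\ge2$, the function $\alpha_f$ is then a polynomial of degree at most two. It tends to zero at infinity, hence $f=0$.
\end{proof}

\section{Applications}\label{S:app}

\subsection{Proof of the Main Theorem}

\textbf{Step 1.} The profiles.
Choose open balls $U_1,U_2,V\subset\R^{m-1}$ with disjoint closures. Choose nonzero nonnegative smooth functions $f_1,f_2,f$ with compact support in them, respectively.

Cut $\R^{m-1}$ into cubes of side $1/k$. In the interior of each cube meeting $\supp f$, place two disjoint closed balls of radius $1/(5k)$. Inside each ball put a rescaled copy of a fixed nonnegative bump function, normalized so that its integral equals the integral of $f$ over the cube. Let $f_3$ be the sum of the bumps in the first balls, and $f_4$ the sum of those in the second balls. Let $U_3,U_4$ be the corresponding unions of open balls.

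For large $k$, the functions $f_3,f_4$ are supported in $V$ and bounded independently of $k$. Both converge weakly to $f$ as $k\to\infty$. By Lemma \ref{L:shear},
\[
\mathcal Q(f_3+f_4)\to4\mathcal Q(f)>0,\qquad0\le\mathcal Q(f_3-f_4)\to0 .
\]
Fix $k$ so large that
\begin{equation}\label{E:choice}
\mathcal Q(f_3+f_4)>2N\,\mathcal Q(f_3-f_4).
\end{equation}
From now on, Sections \ref{S:graphs} and \ref{S:cmi} are applied to these four profiles.

\textbf{Step 2.} The boundary data.
For $0<\delta'\le\delta$, $0\le\tau<1$ and $X\subset\{1,2,3,4\}$, define $c^X$ by
\[
c_i^X=\begin{cases}\delta'(1,\tau)&i\in X\\0&i\notin X\end{cases}\quad(i=1,2),\qquad
c_i^X=\begin{cases}\delta(\tau,1)&i\in X\\-\delta(\tau,1)&i\notin X\end{cases}\quad(i=3,4).
\]
Choose $\theta\in C_c^\infty(\R^{m-1})$ with $|\theta|\le1$, equal to $1$ on $U_1\cup U_2$ and to $-1$ on $U_3\cup U_4$. The functions $1\pm\theta$ are nonnegative with bounded Hessian, so $|\nabla\theta|^2\le C_\theta(1-\theta^2)$ for some constant $C_\theta$. Put $h_0:=2\delta\max_i\|f_i\|_\infty$. Fix $\delta$ so small that $4h_0^2C_\theta\le1$ and that every $c^X$ lies in $\cB$, for all $\delta'$ and $\tau$.

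Let $I_{\delta',\tau}(i:j\,|\,X)$ be the limit in Proposition \ref{P:limit}, formed from the four graphs with data $c^{Xi}$, $c^{Xj}$, $c^X$, $c^{Xij}$. It is continuous in $\tau\in[0,1)$.

\textbf{Step 3.} The inequality.
First let $\tau=0$. The four graphs entering $I_{\delta',0}(3:4\,|\,\emptyset)$ lie in $\{a=0\}$, where $F\equiv1$. Hence
\[
I_{\delta',0}(3:4\,|\,\emptyset)=0 .
\]
By Propositions \ref{P:limit} and \ref{P:null} and the continuity of $J_{12}$, as $\delta'\downarrow0$ we have
\begin{align*}
(\delta\delta')^{-2}\,I_{\delta',0}(1:2\,|\,\emptyset)&\longrightarrow\mathcal Q(f_3+f_4),\\
(\delta\delta')^{-2}\,I_{\delta',0}(1:2\,|\,i)&\longrightarrow\mathcal Q(f_3-f_4),\qquad i=3,4 .
\end{align*}
By \eqref{E:choice}, the strict inequality in assertion 3 of the theorem holds for $\tau=0$ and some $\delta'>0$. By continuity it also holds for some $\tau\in(0,1)$. Fix these values.

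\textbf{Step 4.} The slice and the regions.
On $\{z=0\}$ put $t=(a-b)/\sqrt2$ and $\xi=(a+b)/\sqrt2$, so that the metric is $|\dd y|^2+\dd\xi^2-\dd t^2$. Let $\beta:=(1-\tau)/(1+\tau)\in(0,1)$. Choose $\chi\in C_c^\infty(\R)$ with $\chi(\xi)=\xi$ for $|\xi|\le h_0$, $|\chi'|\le1$ and $|\chi|\le2h_0$. Consider the hypersurface
\[
t=\beta\,\theta(y)\chi(\xi).
\]
The squared gradient of the right side is at most
\[
\beta^2\big(\theta^2+4h_0^2C_\theta(1-\theta^2)\big)\le\beta^2<1 .
\]
So the hypersurface is spacelike, and it agrees with $\{t=0\}$ outside a compact set. Together with $i^0$, it is a smooth spacelike Cauchy hypersurface of $\partial M$. We use $(y,\xi)$ as coordinates on it.

Let $h_i:=(1+\tau)\delta'f_i/\sqrt2$ for $i=1,2$, and $h_i:=(1+\tau)\delta f_i/\sqrt2$ for $i=3,4$. Define
\begin{align*}
A_0&:=\{\xi\le-h_3(y)-h_4(y)\}\cup\{i^0\},\\
A_i&:=\{0<\xi\le h_i(y)\}\qquad(i=1,2),\\
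A_i&:=\{-h_i(y)<\xi\le h_i(y)\}\qquad(i=3,4).
\end{align*}
These sets are pairwise disjoint. Each $A_X$ is the closed region below the graph of a smooth compactly supported function of $y$, so it is a closed ball with smooth boundary. The choice of $\beta$ and $\theta$ gives $\partial A_X=\Gamma_{c^X}$.

Assertion 1 now follows from Theorem \ref{T:unique} and Remark \ref{R:homology}, assertion 2 from Proposition \ref{P:limit}, and assertion 3 from Step 3. \qed

\subsection{Graph models and stabilizer states}

\begin{corollary}
Take the regions of the Main Theorem and any sufficiently small $\varepsilon>0$. The numbers $S_\varepsilon(A_X)$ are not the min-cut values of a weighted graph. They are also not a limit of positive multiples of the corresponding entropies of stabilizer states.
\end{corollary}

\begin{proof}
These numbers violate \eqref{Ing} strictly. Min-cut values satisfy \eqref{Ing} by Proposition \ref{P:static}. Inequality \eqref{Ing} is balanced, and it holds for ranks of subspaces: apply Ingleton's inequality \cite{Ing} in the quotient by the subspace labelled $0$. Stabilizer entropies satisfy all balanced linear rank inequalities \cite{GW,LMRW}.
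\end{proof}

\begin{remark}[The dimension]
The restriction $m\ge2$ cannot be removed. For $m=1$ the extremal surfaces are geodesics, which have no shear, and the inequalities proved by contraction maps hold by \cite{CD}.
\end{remark}

\begin{remark}[The light cone test]
There is no conflict with \cite{GHH,GHHS}, where the regions lie on one light cone. In our coordinates that corresponds to $a\equiv0$ or $b\equiv0$. The violation comes from the term $-\frac12|\nabla a|^2|\nabla b|^2$ in \eqref{E:F}, which is present only when both null directions are used.
\end{remark}

\appendix
\section{Appendix: the conditional Ingleton inequality for minimal cuts}

Consider a finite graph with nonnegative edge weights and six distinguished vertices $0,1,2,3,4,\infty$. For $X\subset\{1,2,3,4\}$, let $S(X)$ be the least cut weight of a vertex set whose distinguished vertices are exactly $X\cup\{0\}$. By \cite{Bao}, RT entropies are of this form. We use the contraction method of that paper. An equivalent constraint on cut-representable submodular functions appears in \cite{ZCJ}.

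\begin{proposition}\label{P:static}
Min-cut values satisfy \eqref{Ing}, that is,
\[
S(13)+S(23)+S(14)+S(24)+S(12)\ge S(1)+S(2)+S(34)+S(123)+S(124).
\]
\end{proposition}

\begin{proof}
Let $p,q,r,s,w$ be the indicator functions of minimizing sets for the five terms on the left, in that order. Writing products for conjunctions, define
\begin{gather*}
V_{123}=p\vee q\vee w,\qquad V_{124}=r\vee s\vee pw\vee qw,\\
V_{34}=pq\vee rs\vee psw\vee qrw,\qquad V_1=prw\vee pqrs,\qquad V_2=qsw .
\end{gather*}
This is a monotone map $\{0,1\}^5\to\{0,1\}^5$. It preserves the number of entries equal to $1$, as the following table shows.
\[
\begin{array}{l|l}
\text{inputs equal to }1&\text{outputs equal to }1\\\hline
\text{none}&\text{none}\\
p;\ q;\ w&V_{123}\\
r;\ s&V_{124}\\
pq&V_{123},V_{34}\\
rs&V_{124},V_{34}\\
\text{any other pair}&V_{123},V_{124}\\
prw&V_{123},V_{124},V_1\\
qsw&V_{123},V_{124},V_2\\
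\text{any other triple}&V_{123},V_{124},V_{34}\\
pqrs;\ pqrw;\ prsw&V_{123},V_{124},V_{34},V_1\\
pqsw;\ qrsw&V_{123},V_{124},V_{34},V_2\\
\text{all}&\text{all}
\end{array}
\]
Changing one input therefore changes exactly one output, so the map does not increase Hamming distance. Thus each edge is cut by the sets $V_X$ no more often than by the five minimizers.

At the vertices $1,2,3,4$, the inputs equal to $1$ are $prw$, $qsw$, $pq$, $rs$, respectively. At the vertex $0$ all inputs equal $1$, and at $\infty$ none does. By the table, each $V_X$ is a competitor for $S(X)$. Summing over the edges proves the inequality.
\end{proof}

\end{document}
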